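\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
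\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\adeg}{\widehat{\operatorname{deg}}}

\begin{document}

\title[Small pluricanonical sections]{Small pluricanonical sections \\ on arithmetic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an arithmetic analogue of the semipositivity theorem of Fujita, Kawamata and Viehweg in every dimension. A variety of general type over a number field has integral pluricanonical forms which define a birational map and whose $L^{2/m}$-norms are bounded explicitly by geometric invariants. The same method extends Bost's lower bound for the Faltings height from abelian varieties to Calabi--Yau varieties, and Zhang's absolute Minkowski theorem from projective spaces to all Fano manifolds. For projective spaces our constant is optimal.
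\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the arithmetic positivity of the canonical class. Kawaguchi and Moriwaki \cite{KM} defined arithmetic semi-ampleness and weak positivity in terms of small sections. They then carried two positivity theorems for families over to Arakelov geometry: the relative Bogomolov inequality and the Cornalba--Harris--Bost inequality. Both start from a semistability hypothesis. The theorem for which weak positivity was invented needs no such hypothesis, and it is this theorem that we carry over.

We first recall the geometric case. Let $f : \cX \to T$ be a fibration of a smooth complex projective variety over a curve. By Fujita \cite{Fu} and Kawamata \cite{Ka}, the bundles $f_*\OO(mK_{\cX/T})$ are semipositive, and Viehweg \cite{Vi} extended this to an arbitrary base. In particular, the Hodge line bundle of a family of Calabi--Yau varieties has non-negative degree. A related theorem of Koll\'ar, Miyaoka and Mori \cite{KMM} says that $-K_{\cX/T}$ is never ample.

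Over a number field, such statements can hold only up to an archimedean constant, and for a single variety some constant always exists. The problem is to find one that depends neither on the number field nor on the height of the variety. For curves, this is done by Faltings' theorem that the dualizing sheaf with the Arakelov metric is nef \cite{Fa2}. For abelian varieties it is Bost's lower bound for the Faltings height \cite{Bo}. For projective spaces it is the absolute Minkowski theorem of Roy--Thunder \cite{RT} and Zhang \cite{Zh}. Andreasson and Berman \cite{AB1,AB2} treated K-semistable toric Fano varieties and diagonal Fano hypersurfaces. Each of these proofs uses the special structure of the variety.

Two obstacles stand in the way of a general result. The first is that the geometric proofs differentiate along the base, through Hodge theory, curvature formulae \cite{BP,Ts1} or deformations of curves. We differentiate only along the fiber. The Wronskian of sections of a divisor $P$ is, up to a multiple, a section of $P + \theta K_X$ with $\theta > 0$, and it is integral when they are. Thus an iteration of Wronskians moves integral sections towards the canonical class.

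The second obstacle is to bound a Wronskian at the infinite places. Cauchy's estimates depend on the shape of $X(\CC)$, and they blow up when $X(\CC)$ is close to a singular variety. We use instead a sharp higher-dimensional version of the Pl\"ucker formulae (cf.\ Theorem~\ref{thm:plucker}). It bounds an integral norm of the Wronskians by volumes of divisors alone, and H\"older's inequality carries this bound through the iteration.

Now let $X$ be a smooth, projective and geometrically connected variety of dimension $n \geq 1$ over a number field $K$. A \emph{smooth model} of $X$ is a smooth separated $O_K$-scheme $\cX$ of finite type with generic fiber $X$ and with no empty fiber. It need not be proper, and one exists as soon as $X(K) \neq \emptyset$. For an ample $\QQ$-divisor $A$, let $\epsilon(A)$ be the infimum of its Seshadri constants at all points. We put
\[
\gamma_n = \frac{\pi^n}{n!}\, e^{nH_{n+1}}, \qquad H_{n+1} = 1 + \frac12 + \cdots + \frac1{n+1}.
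\]

\begin{Main}[cf.\ Theorem~\ref{thm:big}]\label{thm:A}
Suppose that $X$ is of general type, and write $K_X = A + E$ with $\QQ$-divisors $A$ ample and $E$ effective. Let $\cX$ be a smooth model of $X$, and let
\[
C > \gamma_n \left( \frac{1}{\epsilon(A)} + \frac{1}{n+1} \right)^n \vol(K_X).
\]
Then, for all sufficiently large and divisible $m$, there are $s_1, \ldots, s_r \in H^0(\cX, mK_{\cX/O_K})$ with the following properties.
\begin{enumerate}
\item Their span contains every section of $mK_X$ vanishing along $mE$. In particular, they embed $X \setminus \Supp(E)$.
\item For every $\sigma : K \to \CC$,
\[
\int_{X_\sigma} \left( |s_1|^2 + \cdots + |s_r|^2 \right)^{1/m} \leq C .
\]
\end{enumerate}
\end{Main}

No minimality is assumed, either of $X$ or of $\cX$. As in the geometric case, a semi-ample divisor may be added to $K_X$. The next result concerns the stable Faltings height $h_F$ of a variety of Kodaira dimension zero, which is defined in \S\ref{subsec:height}.

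\begin{Main}[cf.\ Theorem~\ref{thm:cy}]\label{thm:B}
If $K_X \sim_{\QQ} 0$ and $L$ is ample, then
\[
h_F(X) \geq -\frac12 \log \left( \gamma_n \frac{(L^n)}{\epsilon(L)^n} \right).
\]
In particular, $h_F(X) \geq -\frac12 \log (L^n) - c(n)$ for every ample line bundle $L$, with an explicit constant $c(n)$. A similar bound holds for Calabi--Yau varieties with canonical singularities.
\end{Main}

For elliptic curves Theorem~\ref{thm:B} gives $h_F \geq -1.3224$, while the true minimum is $-1.3211\ldots$ Our last result is the analogue of the theorem of Koll\'ar, Miyaoka and Mori.

\begin{Main}[cf.\ Theorem~\ref{thm:fano}]\label{thm:C}
Let $\cY$ be a normal projective model of a Fano manifold $X$ over $O_K$. Assume that $-K_{\cY/O_K}$ is relatively ample and that the smooth locus of $\cY$ meets every fiber. Give $-K_X$ a continuous semipositive metric whose volume form has total mass $1$ on each $X_\sigma$, and let $h$ be the associated height. Then
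\[
\inf_{x \in X(\overline{K})} h(x) \leq \frac12 \log \left( \gamma_n \frac{((-K_X)^n)}{\epsilon(-K_X)^n} \right).
\]
The right hand side is bounded in terms of $n$ alone.
\end{Main}

Berman \cite{Be} deduced an inequality of this shape, for K-semistable $X$ and with a different constant, from the height conjecture of \cite{AB1}, and he related it to the Manin--Peyre conjecture. Theorem~\ref{thm:C} is unconditional and needs no stability. Its precise form has a smaller constant, which for $\PP^n$ is the best possible one (cf.\ \S\ref{subsec:compare}).

Some things are not proved here. The constants in Theorems~\ref{thm:A} and~\ref{thm:B} depend on a polarization, and not only on $n$. When $K_X$ is merely pseudo-effective, we obtain small sections only after adding a small ample divisor, with a bound that may grow as this divisor shrinks (cf.\ Theorem~\ref{thm:psef}). Theorem~\ref{thm:C} bounds the minimal height of a point, so it does not settle the conjecture of \cite{AB1} on the height of $\cY$ itself.

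Several ingredients have a history. Arakelov \cite{Ar} used Wronskians to prove the positivity of the dualizing sheaf of a family of curves. Theorem~\ref{thm:plucker} is modelled on the infinitesimal Pl\"ucker formulae for curves \cite[Chapter~2, \S4]{GH}. Wronskians in several variables and filtrations by jets have recently been applied to other geometric problems in \cite{Et,LZ,Xu}. The idea of controlling an iteration of metrics on adjoint bundles by H\"older's inequality is borrowed from Tsuji's iteration of Bergman kernels \cite{Ts2}.

\section{Systems of sections on arithmetic varieties}

\subsection{Notation for models and metrics}
Except in \S\ref{sec:plucker}, we fix $X$ as in the introduction and a smooth model $\cX$ of $X$. If $X(K) \neq \emptyset$, a weak N\'eron model \cite[Chapter~3]{BLR} is an example. We write $K_{\cX}$ for a relative canonical divisor of $\cX$ over $O_K$. Script letters $\cP, \cL, \ldots$ denote $\QQ$-divisors on $\cX$, and $P, L, \ldots$ their restrictions to $X$. Whenever sections of $m\cP$ occur, $m\cP$ is assumed to be integral. The canonical section of an effective divisor $D$ is denoted by $1_D$.

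The volume $\vol(P) = \limsup_m n!\, h^0(X, mP)/m^n$ is a continuous function of the numerical class of $P$. It does not decrease when a pseudo-effective divisor is added \cite[\S2.2]{La}.

Metrics are written additively. A \emph{weight} $\phi$ on $P$ is a metric over $X(\CC) = \coprod_\sigma X_\sigma$, invariant under complex conjugation, for which a section $s$ of $mP$ has squared norm $|s|^2 e^{-m\phi}$. The value $-\infty$ is allowed. A weight $\psi$ on $K_X$ defines a volume form, which we denote by $e^{\psi}$. Locally it is
\[
e^{\psi} \prod_{a=1}^n \frac{\sqrt{-1}}{2}\, dz_a \wedge d\bar z_a ,
\]
where $\psi$ is expressed in the frame $dz_1 \wedge \cdots \wedge dz_n$.

Let $K'$ be a finite extension of $K$, and let $x \in \cX(O_{K'})$ be a point at whose conjugates $x_\tau$ $(\tau : K' \to \CC)$ the weight $\phi$ is finite. Its height is $h_{(\cP, \phi)}(x) = \adeg\, x^*(\cP, \phi)/[K':\QQ]$. If $s \in H^0(\cX, m\cP)$ and $s(x) \neq 0$, then
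\begin{equation}\label{eq:product}
h_{(\cP, \phi)}(x) \geq -\frac{1}{2[K':\QQ]} \sum_{\tau} \left( \frac1m \log |s|^2 - \phi \right)(x_\tau).
\end{equation}

\subsection{Systems of sections}\label{subsec:systems}
A \emph{system of level $m$ on $\cP$} is a finite family $\bs = (s_1, \ldots, s_r)$ in $H^0(\cX, m\cP)$, not all zero. Repetitions are allowed. We put $|\bs|^2 = \sum_i |s_i|^2$, and we call
\[
\psi_{\bs} = \frac1m \log |\bs|^2
\]
the weight of $\bs$.

Let $\mathfrak b \subseteq \OO_X$ be the base ideal of $\bs$ on the generic fiber, and let $D$ be an effective $\QQ$-divisor on $X$. We say that $\bs$ is \emph{bounded by $D$} if $\ord_\Gamma(\mathfrak b) \leq m \ord_\Gamma(D)$ for every prime divisor $\Gamma$ on every normal projective birational model of $X$. In this case the $s_i$ have no common zero on $X \setminus \Supp(D)$. A system bounded by $0$ is called \emph{free}. No condition is imposed on the base locus in the closed fibers.

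\begin{Lemma}\label{lem:product}
Let $\bs$ and $\bs'$ be systems on $\cP$ and $\cP'$, bounded by $D$ and $D'$. For positive rational numbers $a$ and $a'$, there is a system on $a\cP + a'\cP'$ with weight $a\psi_{\bs} + a'\psi_{\bs'}$ which is bounded by $aD + a'D'$.
\end{Lemma}

\begin{proof}
Let $m$ and $m'$ be the levels, and let $l$ be sufficiently divisible. Take all ordered products of $la/m$ members of $\bs$ and $la'/m'$ members of $\bs'$.
\end{proof}

In the same way, the level of a system can be replaced by any multiple without changing its weight. The next lemma enlarges a system at a negligible cost.

\begin{Lemma}\label{lem:enlarge}
Let $\bs$ be a system on $\cP$ bounded by $D$. There is a constant $c$ with the following property. For all sufficiently large and divisible $l$, there is a system $\bt$ of level $l$ on $\cP$ such that $\psi_{\bt} \leq \psi_{\bs} + c/l$ and the $K$-span of $\bt$ contains $1_{lD} \cdot H^0(X, l(P - D))$.
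\end{Lemma}

\begin{proof}
Let $m$ be the level of $\bs$, and let $\mu : X' \to X$ be the normalized blow-up of its base ideal $\mathfrak b$. Write $\mathfrak b\, \OO_{X'} = \OO(-G)$ and $P' = m\mu^*P - G$. The $s_i$ generate $\OO(P')$, so they define a morphism $g : X' \to \PP^{r-1}$. Since $g_*\OO_{X'}$ is coherent,
\[
R = \bigoplus_{k \geq 0} H^0(X', kP') \subseteq \bigoplus_{k \geq 0} H^0(X, kmP)
\]
is a finitely generated module over $K[s_1, \ldots, s_r]$. Choose homogeneous generators $t_a \in R_{k_a}$. After multiplying them by a positive integer, we may assume that $t_a \in H^0(\cX, k_a m\cP)$. As $X'(\CC)$ is compact, there are constants $c_a$ with $|t_a|^2 \leq c_a |\bs|^{2k_a}$.

For $l = km$ with $k$ large, let $\bt$ consist of the products $s^\alpha t_a$ with $|\alpha| = k - k_a$. Then $\bt$ spans $R_k$, and $|\bt|^2 \leq (\sum_a c_a) |\bs|^{2k}$. Finally, $G \leq m\mu^*D$ by hypothesis, so $R_k$ contains $1_{lD} \cdot H^0(X, l(P-D))$.
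\end{proof}

Let $\phi$ be a continuous weight on $N$. We say that $(\cN, \phi)$ is \emph{semi-ample} if, for every $\eta > 0$, there is a free system on $\cN$ with weight at most $\phi + \eta$. The pair $(0,0)$ is an example. More generally, suppose that some multiple of $(\cN, \phi)$ is generated by small sections at every point of $X$ with respect to $X(\CC)$, in the sense of \cite{KM}. That is, finitely many integral sections of sup-norm at most $1$ have no common zero on $X$. The number of monomials of degree $k$ in these sections is polynomial in $k$, so they form a free system of weight at most $\phi + O(\log k/k)$. Hence $(\cN,\phi)$ is semi-ample.

\subsection{Seshadri constants and jets}\label{subsec:seshadri}
Let $A$ be an ample $\QQ$-divisor on $X$. We put $\epsilon(A) = \inf_x \epsilon(A; x)$, where $x$ runs over $X(\overline K)$. This is a positive number, and $\epsilon(A) \geq 1/m$ if $mA$ is base point free \cite[\S5.1]{La}. We need the following uniform version of a standard fact.

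\begin{Lemma}\label{lem:jets}
Let $\epsilon$ be a rational number with $0 < \epsilon < \epsilon(A)$. For all sufficiently large and divisible $l$, the sections of $lA$ generate $l\epsilon$-jets at every point of $X$.
\end{Lemma}

\begin{proof}
Choose a rational number $\epsilon'$ with $\epsilon < \epsilon' < \epsilon(A)$. Let $I$ be the ideal of the diagonal of $X \times X$. Let $G$ be the exceptional divisor of its blow-up, and let $p, q$ be the two projections of the blow-up to $X$. The fiber of $q$ over $x$ is the blow-up of $X$ at $x$, so $p^*A - \epsilon' G$ is $q$-ample. By Serre vanishing,
\[
R^1 \mathrm{pr}_{2*} \bigl( I^{l\epsilon'} \otimes \mathrm{pr}_1^*\OO(lA) \bigr) = R^1 q_* \OO\bigl(l(p^*A - \epsilon' G)\bigr) = 0
\]
for large and divisible $l$. Hence $lA$ generates $(l\epsilon' - 1)$-jets everywhere, and $l\epsilon' - 1 \geq l\epsilon$ for large $l$.
\end{proof}

\begin{Remark}\label{rem:AS}
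By Angehrn and Siu \cite{AS}, $K_X + B$ is base point free if $B$ is an ample line bundle with $(B^d \cdot Z)^{1/d} \geq \binom{n+1}{2} + 1$ for every subvariety $Z$ of dimension $d \geq 1$. Put $b_n = \binom{n+1}{2} + 2$. It follows that an ample line bundle $L$ satisfies $\epsilon(L) \geq 1/b_n$ in each of the three cases $L = K_X$, $K_X \equiv 0$ and $L = -K_X$.
\end{Remark}

\section{A Pl\"ucker inequality for Wronskians}\label{sec:plucker}

\subsection{Multiplication on symmetric powers}
Let $S_i$ be the space of complex homogeneous polynomials of degree $i$ in $\xi_1, \ldots, \xi_n$. We put
\[
r_i = \dim S_i, \qquad R_i = r_0 + \cdots + r_i = \binom{n+i}{n}, \qquad w_i = \binom{n+i}{n+1} = \frac{i R_i}{n+1}.
\]
These numbers satisfy
\begin{equation}\label{eq:binom}
nR_i = (n+i)\, r_i = (i+1)\, r_{i+1}, \qquad n w_j = \sum_{i=0}^{j} i\, r_i = \sum_{i=0}^{j-1} (R_j - R_i).
\end{equation}
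For a Hermitian metric $h$ on $S_i$, we set
\[
d(h) = \left( \frac{\det \bigl( h(\xi^\alpha, \xi^\beta) \bigr)_{|\alpha| = |\beta| = i}}{\prod_{|\alpha| = i} \alpha!} \right)^{1/r_i}.
\]

\begin{Lemma}\label{lem:sym}
Let $h$ and $h'$ be Hermitian metrics on $S_i$ and $S_{i+1}$. For $\xi \in S_1$, let $g(\xi)$ be the squared Hilbert--Schmidt norm of the multiplication $\xi : (S_i, h) \to (S_{i+1}, h')$. Then the determinant of the Hermitian form $g$ in the basis $\xi_1, \ldots, \xi_n$ satisfies
\[
(\det g)^{1/n} \geq R_i\, \frac{d(h')}{d(h)} .
\]
\end{Lemma}

\begin{proof}
The form $g$ is positive definite. A change of the basis $\xi_1, \ldots, \xi_n$ by an element of $\mathrm{SL}_n(\CC)$ changes none of $\det g$, $d(h)$ and $d(h')$. So we may assume that the matrix of $g$ is scalar, and then $n (\det g)^{1/n} = \sum_a g(\xi_a)$.

Order the monomials lexicographically and orthogonalize them in $S_i$ and in $S_{i+1}$. This gives orthogonal bases $e_\alpha = \xi^\alpha + (\text{smaller monomials})$. Write $\|e_\alpha\|^2 = \alpha!\, x_\alpha$. Then $d(h)$ and $d(h')$ are the geometric means of the $x_\alpha$ with $|\alpha| = i$ and with $|\alpha| = i+1$ respectively.

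Let $1_a$ be the $a$-th unit vector. The polynomial $\xi_a e_\alpha$ is $\xi^{\alpha + 1_a}$ plus smaller monomials, so $\|\xi_a e_\alpha\| \geq \|e_{\alpha + 1_a}\|$. Therefore
\[
\sum_a g(\xi_a) = \sum_{a} \sum_{|\alpha| = i} \frac{\|\xi_a e_\alpha\|^2}{\|e_\alpha\|^2} \geq \sum_a \sum_{|\alpha| = i} (\alpha_a + 1)\, \frac{x_{\alpha + 1_a}}{x_\alpha}.
\]
The coefficients $\alpha_a + 1$ have sum $(n+i) r_i = nR_i$. Each $x_\alpha$ with $|\alpha| = i$ occurs in denominators with total coefficient $n + i$. Each $x_\beta$ with $|\beta| = i+1$ occurs in numerators with total coefficient $i+1$. By \eqref{eq:binom} and the weighted inequality of arithmetic and geometric means, the last sum is at least $nR_i\, d(h')/d(h)$.
\end{proof}

\subsection{Wronskians}\label{subsec:wronskian}
Let $\cX$ be smooth of relative dimension $n$ over a ring, and let $\cP$ be a line bundle on $\cX$. The bundle of $j$-jets of $\cP$ has a filtration with quotients $\Sym^i \Omega_{\cX} \otimes \cP$ for $0 \leq i \leq j$. By \eqref{eq:binom}, its determinant is $R_j \cP + w_j K_{\cX}$. Hence $R_j$ sections of $\cP$ have a \emph{Wronskian}
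\[
W(s_1, \ldots, s_{R_j}) \in H^0(\cX, R_j \cP + w_j K_{\cX}).
\]
In \'etale coordinates and a local frame of $\cP$, it is the determinant of the divided derivatives $\partial^\alpha s_k / \alpha!$ with $|\alpha| \leq j$. It is multilinear and alternating, and it does not vanish where the $s_k$ generate $j$-jets. By the Leibniz rule,
\begin{equation}\label{eq:leibniz}
W(t s_1, \ldots, t s_{R_j}) = t^{R_j}\, W(s_1, \ldots, s_{R_j})
\end{equation}
for any section $t$ of another line bundle. For a finite family $\bs$, we denote by $W^j(\bs)$ the family of the Wronskians of all subfamilies with $R_j$ members.

\begin{Theorem}\label{thm:plucker}
Let $X$ be a connected complex projective manifold of dimension $n$. Let $\bs$ be a finite family of sections of a line bundle $P$ which generates $j$-jets at some point, where $j \geq 1$. Put $p_i = (R_j - R_i)/(n w_j)$ for $0 \leq i < j$. Then
\[
\int_X \left( \frac{|W^j(\bs)|^2}{|\bs|^{2R_j}} \right)^{1/w_j}
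\leq \frac{\pi^n}{n!} \Bigl( \prod_{|\alpha| \leq j} \alpha! \Bigr)^{-1/w_j} \prod_{i=0}^{j-1} \vol\Bigl( P + \frac{i}{n+1} K_X \Bigr)^{p_i}.
\]
\end{Theorem}

\begin{proof}
Let $X^\circ$ be the dense Zariski open set on which $\bs$ generates $j$-jets. For $0 \leq i \leq j$ put $\psi_i = \log |W^i(\bs)|^2$, a weight on $R_iP + w_iK_X$. Put also $\psi_{-1} = 0$ and
\[
u_i = \frac{1}{r_i} \Bigl( \psi_i - \psi_{i-1} + \sum_{|\alpha| = i} \log \alpha! \Bigr).
\]
Then $u_i$ is a weight on $P + (i/n) K_X$ over $X^\circ$. Hence $e^{n(u_{i+1} - u_i)}$ is a volume form on $X^\circ$.

\medskip
{\bf Step 1.}\quad Let $dd^c = (\sqrt{-1}/2\pi)\, \partial\bar\partial$. We claim that on $X^\circ$, for $0 \leq i < j$,
\begin{equation}\label{eq:pointwise}
(dd^c \psi_i)^n \geq \frac{n!}{\pi^n}\, R_i^n\, e^{n(u_{i+1} - u_i)} .
\end{equation}
Choose coordinates and a frame of $P$ near a point of $X^\circ$, and regard $\bs$ as a holomorphic map to $\CC^r$. At this point, let $F_i \subseteq \CC^r$ be the span of the $\partial^\alpha \bs$ with $|\alpha| \leq i$, and let $G_i$ be the orthogonal complement of $F_{i-1}$ in $F_i$. We identify $S_i$ with $G_i$ by sending $\xi^\alpha$ to the orthogonal projection of $\partial^\alpha \bs$. This gives a metric $h_i$ on $S_i$. Since
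\[
e^{\psi_i} = \Bigl\| \bigwedge_{|\alpha| \leq i} \frac{\partial^\alpha \bs}{\alpha!} \Bigr\|^2 ,
\]
we have $d(h_i) = e^{u_i}$.

Let $v_1, \ldots, v_{R_i}$ be linear combinations, with constant coefficients, of the maps $\partial^\alpha \bs$ $(|\alpha| \leq i)$ which are orthonormal at our point. Then $\psi_i$ and $\log \det (\langle v_a, v_b \rangle)$ differ by a constant. Identify $\xi_a$ with $\partial/\partial z_a$. For $\xi \in S_1$, differentiation gives
\[
\partial_\xi \bar\partial_\xi \psi_i = \sum_a \|\partial_\xi v_a\|^2 - \sum_{a,b} |\langle \partial_\xi v_a, v_b \rangle|^2
\]
at our point. This is the squared Hilbert--Schmidt norm of the linear map $F_i \to F_i^\perp$ which sends $\partial^\alpha \bs$ to the projection of $\partial_\xi \partial^\alpha \bs$. The map kills $F_{i-1}$, and on $G_i$ it is the multiplication $\xi : S_i \to S_{i+1}$. Thus the complex Hessian of $\psi_i$ is the form $g$ of Lemma~\ref{lem:sym} for $h_i$ and $h_{i+1}$. The density of $(dd^c\psi_i)^n$ is $(n!/\pi^n) \det g$, so \eqref{eq:pointwise} follows.

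\medskip
{\bf Step 2.}\quad Let $Q$ be the moving part of the linear system spanned by $W^i(\bs)$ on a resolution of its base ideal. The form $dd^c\psi_i$ is the pull-back of a Fubini--Study form by the morphism attached to this system. Hence
\[
\int_{X^\circ} (dd^c\psi_i)^n = (Q^n) = \vol(Q) \leq \vol(R_iP + w_iK_X).
\]
Since $w_i/R_i = i/(n+1)$, we obtain from \eqref{eq:pointwise}
\begin{equation}\label{eq:mass}
\int_{X^\circ} e^{n(u_{i+1} - u_i)} \leq \frac{\pi^n}{n!} \vol\Bigl( P + \frac{i}{n+1} K_X \Bigr).
\end{equation}
By \eqref{eq:binom} the $p_i$ have sum $1$, and summation by parts gives
\[
\sum_{i=0}^{j-1} p_i\, n (u_{i+1} - u_i) = \frac{1}{w_j} \sum_{i=0}^{j} r_i (u_i - u_0)
= \frac{1}{w_j} \Bigl( \psi_j - R_j \psi_0 + \sum_{|\alpha| \leq j} \log \alpha! \Bigr).
\]
The theorem now follows from \eqref{eq:mass} and H\"older's inequality with exponents $1/p_i$.
\end{proof}

\subsection{Asymptotic behavior of the constants}
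Let $\rho$ be the probability measure $\frac{n+1}{n}(1 - y^n)\, dy$ on $[0,1]$.

\begin{Lemma}\label{lem:asymptotic}
As $j \to \infty$, the measures $\sum_{i<j} p_i\, \delta_{i/j}$ converge weakly to $\rho$, and
\[
\frac{1}{w_j} \sum_{|\alpha| \leq j} \log \alpha! = n \log j - nH_{n+1} + o(1).
\]
\end{Lemma}

\begin{proof}
The first assertion holds because $p_i = \frac{n+1}{nj}(1 - R_i/R_j)$ and $R_i/R_j = (i/j)^n + O(1/j)$. For the second, note that $\sum_{|\alpha| \leq j} \alpha_1 = w_j$. By symmetry and Stirling's formula,
\[
\frac{1}{n w_j} \sum_{|\alpha| \leq j} \log \alpha! = \log j - 1 + \frac{n+1}{R_j} \sum_{|\alpha| \leq j} \frac{\alpha_1}{j} \log \frac{\alpha_1}{j} + O\Bigl( \frac{\log j}{j} \Bigr).
\]
The third term is a Riemann sum over a simplex. It converges to
\[
n(n+1) \int_0^1 (1-y)^{n-1}\, y \log y \, dy = 1 - H_{n+1}. \qedhere
\]
\end{proof}

For a $\QQ$-divisor $P$ and a number $\epsilon > 0$, we define
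\[
C(P, \epsilon) = \frac{\gamma_n}{\epsilon^n} \exp \int_0^1 \log \vol \Bigl( P + \frac{\epsilon y}{n+1} K_X \Bigr)\, d\rho(y).
\]
Like the volume, $C(P,\epsilon)$ does not decrease when a pseudo-effective divisor is added to $P$.

\section{Semipositivity of adjoint divisors in the arithmetic case}

In this section and the next, $(\cN, \phi)$ is a semi-ample pair on $\cX$, and
\[
\cM = K_{\cX} + \cN .
\]
For a weight $\psi$ on $M$, the expression $e^{\psi - \phi}$ is a volume form. Whenever a number $\epsilon$ has been chosen, we put $\theta = \epsilon/(n+1)$.

\subsection{Adding a multiple of the canonical divisor}
The following proposition is the step that we will iterate.

\begin{Proposition}\label{prop:step}
Let $\bs$ be a system on $\cP$ bounded by $D$. Assume that $P - D$ is ample, and let $\epsilon$ be a rational number with $0 < \epsilon < \epsilon(P - D)$. For every $C > C(P, \epsilon)$, there is a system $\bs'$ on $\cP + \theta K_{\cX}$ which is bounded by $D$ and satisfies
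\[
\int_{X_\sigma} e^{(\psi_{\bs'} - \psi_{\bs})/\theta} \leq C \qquad \text{for every } \sigma .
\]
\end{Proposition}

\begin{proof}
Let $l$ be large and divisible, and put $j = l\epsilon$. Take the system $\bt$ of level $l$ given by Lemma~\ref{lem:enlarge}, and set $\bs' = W^j(\bt)$. Since $w_j = lR_j\theta$, the members of $\bs'$ are sections of $lR_j(\cP + \theta K_{\cX})$ over $\cX$.

By Lemma~\ref{lem:jets}, the Wronskians of sections of $l(P - D)$ have no common zero on $X$. By \eqref{eq:leibniz} and multilinearity, their products with $1_{lR_jD}$ lie in the span of $\bs'$. Hence $\bs'$ is a system of level $lR_j$ bounded by $D$.

From $\psi_{\bt} \leq \psi_{\bs} + c/l$ we get
\[
e^{(\psi_{\bs'} - \psi_{\bs})/\theta} \leq e^{c/(l\theta)}\, e^{(\psi_{\bs'} - \psi_{\bt})/\theta}
= e^{c/(l\theta)} \left( \frac{|W^j(\bt)|^2}{|\bt|^{2R_j}} \right)^{1/w_j}.
\]
We apply Theorem~\ref{thm:plucker} to the line bundle $lP$ on $X_\sigma$. The integral of the right hand side is then at most
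\[
e^{c/(l\theta)}\, \frac{\pi^n}{n!}\, l^n \Bigl( \prod_{|\alpha| \leq j} \alpha! \Bigr)^{-1/w_j} \prod_{i=0}^{j-1} \vol\Bigl( P + \frac{i}{j}\, \theta K_X \Bigr)^{p_i}.
\]
The function $y \mapsto \log \vol(P + y\theta K_X)$ is upper semicontinuous and bounded above on $[0,1]$. By Lemma~\ref{lem:asymptotic}, the upper limit of our bound as $l \to \infty$ is at most $C(P, \epsilon)$.
\end{proof}

The subspace $1_{lD} \cdot H^0(X, l(P-D))$ need not contain any small section. It serves only to control the base locus, while the norm estimate is applied to the whole system $\bt$. This is why we will not need $K_X$ to be nef.

\subsection{The case of a big adjoint divisor}

\begin{Theorem}\label{thm:big}
Suppose that $M = A + E$ with $\QQ$-divisors $A$ ample and $E$ effective. Put
\[
C_0 = \gamma_n \left( \frac{1}{\epsilon(A)} + \frac{1}{n+1} \right)^n \vol(M),
\]
and let $C > C_0$. For all sufficiently large and divisible $m$, there is a system $\bs$ of level $m$ on $\cM$ whose span contains $1_{mE} \cdot H^0(X, mA)$ and which satisfies
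\[
\int_{X_\sigma} |\bs|^{2/m} e^{-\phi} \leq C \qquad \text{for every } \sigma .
\]
\end{Theorem}

\begin{proof}
Since $N$ is pseudo-effective, $\vol(M + y\theta K_X) \leq (1 + \theta)^n \vol(M)$ for $0 \leq y \leq 1$. Hence we can choose a rational number $\epsilon < \epsilon(A)$, a number $C' > C(M, \epsilon)$ and a number $\eta > 0$ with $e^{\eta} C' < C$. Let $\chi \leq \phi + \eta$ be the weight of a free system on $\cN$.

We construct systems $\bs_k$ on $\cM$, all bounded by $E$, and we write $\psi_k$ for their weights. For $\bs_0$, take a basis of $1_{lE} \cdot H^0(X, lA)$ with $lA$ base point free, and multiply it by an integer to make it integral. Given $\bs_k$, Proposition~\ref{prop:step} gives a system on $\cM + \theta K_{\cX}$, bounded by $E$, whose weight $\psi_k'$ satisfies $\int_{X_\sigma} e^{(\psi_k' - \psi_k)/\theta} \leq C'$. We have
\[
(\cM + \theta K_{\cX}) + \theta \cN = (1 + \theta) \cM .
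\]
So Lemma~\ref{lem:product} gives a system $\bs_{k+1}$ on $\cM$, bounded by $E$, with weight $\psi_{k+1} = (\psi_k' + \theta\chi)/(1 + \theta)$.

By construction,
\[
\psi_{k+1} - \phi \leq \frac{\theta}{1+\theta} \left( \frac{\psi_k' - \psi_k}{\theta} + \eta \right) + \frac{1}{1+\theta} (\psi_k - \phi).
\]
Put $I_k = \max_\sigma \int_{X_\sigma} e^{\psi_k - \phi}$, which is finite. H\"older's inequality gives
\[
I_{k+1} \leq (e^\eta C')^{\theta/(1+\theta)}\, I_k^{1/(1+\theta)} .
\]
Hence $\limsup_k I_k \leq e^\eta C' < C$, whatever the value of $I_0$. We fix $k$ with $I_k < C$ and apply Lemma~\ref{lem:enlarge} to $\bs_k$.
\end{proof}

The case $(\cN, \phi) = (0,0)$ is Theorem~\ref{thm:A}. Let us also express the result in terms of heights. On each $X_\sigma$, consider the following weight of Narasimhan--Simha type (cf.\ \cite{BP,Ts1}):
\[
\phi_{\mathrm{can}} = \sup \left\{ \frac1m \log |s|^2 \ \middle|\ m \geq 1,\ s \in H^0(X_\sigma, mM),\ \int_{X_\sigma} |s|^{2/m} e^{-\phi} \leq 1 \right\}.
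\]
It is locally bounded above by the submean value inequality.

\begin{Corollary}
In the situation of Theorem~\ref{thm:big}, every $x \in \cX(O_{K'})$ whose generic point lies outside $\Supp(E)$ satisfies
\[
h_{(\cM, \phi_{\mathrm{can}})}(x) \geq -\frac12 \log C_0 .
\]
\end{Corollary}

\begin{proof}
Each member $s$ of the system in Theorem~\ref{thm:big} satisfies $\frac1m \log |s|^2 \leq \phi_{\mathrm{can}} + \log C$, and one of them does not vanish at $x$. Apply \eqref{eq:product} and let $C$ tend to $C_0$.
\end{proof}

\begin{Example}
Let $(\cN,\phi) = (0,0)$. For a curve of genus $g \geq 2$ we take $A = K_X$, and then $C_0 = \pi e^{3/2} g$. If $K_X$ is ample, then $C_0 \leq \gamma_n (b_n + 1)^n (K_X^n)$ by Remark~\ref{rem:AS}. In general, if $B$ is very ample and $aK_X - B$ is effective, then $A = B/a$ gives $C_0 \leq \gamma_n (a+1)^n \vol(K_X)$.
\end{Example}

\subsection{The case of a pseudo-effective adjoint divisor}

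\begin{Theorem}\label{thm:psef}
Suppose that $M$ is pseudo-effective. Let $\cL$ be a $\QQ$-divisor with $L$ ample, and let $\psi_0$ be the weight of a free system on $\cL$. Let $\epsilon$ be a rational number with $0 < \epsilon < \epsilon(L)$, and let $t$ be a positive integral multiple of $\theta$. For every $C > C(L + tM, \epsilon)$, there is a system $\bs$ on $\cL + t\cM$ with
\[
\int_{X_\sigma} e^{(\psi_{\bs} - \psi_0)/t - \phi} \leq C \qquad \text{for every } \sigma .
\]
If $M \sim_{\QQ} E$ with $E$ effective, then $\bs$ can be chosen to be bounded by $tE$.
\end{Theorem}

\begin{proof}
Write $t = q\theta$. Choose a rational number $\delta \geq 0$ with $(1 - t\delta)\, \epsilon(L) > \epsilon$, together with an effective $\QQ$-divisor $E \sim_{\QQ} M + \delta L$. This is possible because $M + \delta L$ is big for $\delta > 0$. In the situation of the last assertion we take $\delta = 0$. Choose $C' > C(L + tM, \epsilon)$ and $\eta > 0$ with $e^\eta C' \leq C$. Let $\chi \leq \phi + \eta$ be the weight of a free system on $\cN$.

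For $0 \leq k \leq q$ we construct a system on $\cL + k\theta\cM$, bounded by $k\theta E$, with weight $\psi_k$. For $k = 0$ it is given. Suppose that it has been constructed for some $k < q$. The divisor
\[
L + k\theta M - k\theta E \sim_{\QQ} (1 - k\theta\delta) L
\]
is ample, and its Seshadri constant exceeds $\epsilon$. Moreover $C(L + k\theta M, \epsilon) \leq C(L + tM, \epsilon) < C'$. Proposition~\ref{prop:step} therefore gives a system on $\cL + k\theta\cM + \theta K_{\cX}$, bounded by $k\theta E$, whose weight $\psi_k'$ satisfies $\int_{X_\sigma} e^{(\psi_k' - \psi_k)/\theta} \leq C'$. By Lemma~\ref{lem:product} we obtain the next system, with weight $\psi_{k+1} = \psi_k' + \theta\chi$.

Summing over $k$, we find
\[
\frac{\psi_q - \psi_0}{t} - \phi \leq \eta + \frac1q \sum_{k=0}^{q-1} \frac{\psi_k' - \psi_k}{\theta},
\]
and H\"older's inequality completes the proof.
\end{proof}

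Note that $C(L + tM, \epsilon) \leq \gamma_n \epsilon^{-n} \vol(L + (t + \theta)M)$. In general this bound grows polynomially in $t$. In the next section we treat a case in which it stays bounded.

\section{Faltings heights of Calabi--Yau varieties}

\subsection{The height of an adjoint divisor of Iitaka dimension zero}\label{subsec:height}
Suppose that $M$ has Iitaka dimension zero. Choose $m_0$ such that $H^0(X, m_0M) = K\Omega$ with $\Omega \neq 0$. For a maximal ideal $\mathfrak p$ of $O_K$, let $e_{\mathfrak p}$ be the least order of $\Omega$, as a rational section of $m_0\cM$, along a component of the fiber over $\mathfrak p$. The fibers are reduced and non-empty, so
\[
\Lambda := H^0(\cX, m_0\cM) = \Bigl( \prod_{\mathfrak p} \mathfrak p^{-e_{\mathfrak p}} \Bigr) \Omega .
\]
We give this invertible $O_K$-module the norms
\[
\|\Omega\|_\sigma = \left( \int_{X_\sigma} |\Omega|^{2/m_0} e^{-\phi} \right)^{m_0/2},
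\]
and we set
\[
h(\cX, \cN, \phi) = \frac{\adeg (\Lambda, \|\cdot\|)}{m_0 [K:\QQ]} .
\]
This number does not depend on $m_0$.

When $X$ has Kodaira dimension zero, we define its \emph{stable Faltings height} $h_F(X)$ to be the infimum of $h(\cX', 0, 0)$ over all finite extensions $K'/K$ and all smooth models $\cX'$ of $X_{K'}$. For an abelian variety, every smooth model maps to the N\'eron model, so $h_F$ is the stable height of \cite{Fa1}. A generalization of the Faltings height in terms of arithmetic intersection numbers is due to Odaka \cite{Od}.

\subsection{The lower bound}

\begin{Theorem}\label{thm:cy}
Let $f : X \to Y$ be a birational morphism onto a normal projective variety. Assume that $M \sim_{\QQ} E$, where $E$ is effective and $f$-exceptional. Let $B$ be an ample $\QQ$-Cartier divisor on $Y$, and let $F$ be an effective $\QQ$-divisor such that $L = f^*B - F$ is ample. Then
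\[
h(\cX, \cN, \phi) \geq -\frac12 \log \left( \gamma_n \frac{(B^n)}{\epsilon(L)^n} \right).
\]
If $E = 0$, then moreover $h(\cX, \cN, \phi) \geq -\frac12 \log C(L, \epsilon)$ for every rational number $\epsilon$ with $0 < \epsilon < \epsilon(L)$.
\end{Theorem}

\begin{proof}
Fix a rational number $\epsilon$ with $0 < \epsilon < \epsilon(L)$. As $E$ is exceptional and $Y$ is normal,
\begin{equation}\label{eq:exceptional}
H^0\bigl(X, m(f^*B + tE)\bigr) = 1_{mtE} \cdot H^0(X, mf^*B) \qquad (t \geq 0).
\end{equation}
Since $F$ and $N$ are pseudo-effective, it follows that $C(L + tM, \epsilon) \leq \gamma_n (B^n)/\epsilon^n$ for all $t \geq 0$. If $E = 0$, then $C(L + tM, \epsilon) = C(L, \epsilon)$. For both assertions it is therefore enough to take a number $C$ with $C > C(L + tM, \epsilon)$ for all $t \geq 0$, and to prove that $h := h(\cX, \cN, \phi) \geq -\frac12 \log C$.

\medskip
{\bf Step 1.}\quad We choose a point at which to apply \eqref{eq:product}. Let $\mathcal V \subseteq \cX$ be the open set on which $\Lambda$ generates $\OO(m_0\cM)$, with the closure of $\Supp(F)$ removed. Its generic fiber is $X \setminus \Supp(E + F)$. For each $\mathfrak p$, it contains the generic point of a component along which $\Omega$ has order $e_{\mathfrak p}$. So $\mathcal V \to \Spec(O_K)$ is surjective.

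Rumely's theorem (\cite{Ru}, \cite[Th\'eor\`eme~1.7]{MB}) states that an irreducible separated $O_K$-scheme of finite type, which surjects onto $\Spec(O_K)$ and has geometrically irreducible generic fiber, has a point in the ring of all algebraic integers. We fix such a point $x \in \mathcal V(O_{K'})$.

On $X_\sigma$, consider the weight $\omega = \frac{1}{m_0} \log (|\Omega|^2/\|\Omega\|_\sigma^2)$ on $M$. With respect to $m_0\omega$, the section $\Omega$ has constant norm $\|\Omega\|_\sigma$. Since $x^*\OO(m_0\cM) = \Lambda \otimes O_{K'}$, we obtain
\[
h_{(\cM, \omega)}(x) = h .
\]
Note also that $\nu = e^{\omega - \phi}$ is a probability measure with bounded density on each $X_\sigma$.

\medskip
{\bf Step 2.}\quad Extend $L$ to a $\QQ$-divisor $\cL$ on $\cX$, and let $\psi_0$ be the weight of a free system on $\cL$. For a positive integral multiple $t$ of $\theta$, let $\bs$ be the system on $\cL + t\cM$ given by Theorem~\ref{thm:psef}. We consider the function
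\[
u_t = \psi_{\bs} - \psi_0 - t\omega .
\]
As $\bs$ is bounded by $tE$, one of its members does not vanish at $x$. By \eqref{eq:product},
\begin{equation}\label{eq:atx}
h_{(\cL, \psi_0)}(x) + t h \geq -\frac{1}{2[K':\QQ]} \sum_\tau u_t(x_\tau).
\end{equation}
The estimate of Theorem~\ref{thm:psef} reads $\int_{X_\sigma} e^{u_t/t}\, d\nu \leq C$. Hence, by Jensen's inequality,
\begin{equation}\label{eq:jensen}
\int_{X_\sigma} u_t \, d\nu \leq t \log C .
\end{equation}

\medskip
{\bf Step 3.}\quad We compare the value of $u_t$ at $x_\tau$ with its mean. Fix a smooth weight $\psi_B$ on $f^*B$, and put $g = \psi_0 + \log |1_F|^2 - \psi_B$. This function is $\nu$-integrable, finite at each $x_\tau$, and independent of $t$.

We may assume that the level $m$ of $\bs$ is as divisible as we like. By \eqref{eq:exceptional}, each $s_i \cdot 1_{mF}$ is the product of $\Omega^{mt/m_0}$ and a section of $mf^*B$. Therefore $u_t + g$ is $dd^c\psi_B$-plurisubharmonic on $X_\sigma$. The $dd^c\psi_B$-plurisubharmonic functions with supremum $0$ form a bounded subset of $L^1(X_\sigma)$ (see \cite{GZ}). Since $\nu$ has bounded density, there is a constant $c$, independent of $t$, with
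\[
\sup_{X_\sigma} (u_t + g) \leq \int_{X_\sigma} (u_t + g)\, d\nu + c .
\]
Together with \eqref{eq:jensen}, this gives $u_t(x_\tau) \leq t \log C + c'$ with $c'$ independent of $t$. We insert this in \eqref{eq:atx}, divide by $t$, and let $t \to \infty$. The result is $h \geq -\frac12 \log C$.
\end{proof}

The constants $c$, $c'$ and $h_{(\cL,\psi_0)}(x)$ do depend on the arithmetic of $X$, but they disappear in the limit. The final bound is unchanged by a finite extension of $K$. Taking $(\cN, \phi) = (0,0)$, we obtain Theorem~\ref{thm:B} in the following form.

\begin{Corollary}\label{cor:cy}
Let $Y$ be a projective variety with canonical singularities and $K_Y \sim_{\QQ} 0$, and let $f : X \to Y$ be a resolution. With $B$ and $L$ as in Theorem~\ref{thm:cy},
\[
h_F(X) \geq -\frac12 \log \left( \gamma_n \frac{(B^n)}{\epsilon(L)^n} \right).
\]
If $K_X \sim_{\QQ} 0$ and $L$ is any ample line bundle on $X$, then
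\[
h_F(X) \geq -\frac12 \log \left( \gamma_n \frac{(L^n)}{\epsilon(L)^n} \right) \geq -\frac12 \log (L^n) - \frac12 \log (\gamma_n b_n^n).
\]
\end{Corollary}

\begin{Example}
Let $G \in \ZZ[x_0, \ldots, x_{n+1}]$ be a form of degree $n + 2$ which defines a smooth hypersurface $X$ over $\QQ$. Assume that each reduction of $G$ modulo a prime is non-zero and has a simple factor. The smooth locus of $\{G = 0\}$ is then a smooth model, and the Poincar\'e residue $\Omega$ generates its canonical bundle. Since $\epsilon(\OO(1)) \geq 1$, we get
\[
\int_{X(\CC)} |\Omega|^2 \leq (n+2)\, \gamma_n ,
\]
however close $X(\CC)$ may be to a degenerate hypersurface.
\end{Example}

\section{Small points on Fano manifolds}

\subsection{An absolute Minkowski theorem}
We will use the following consequence of Zhang's arithmetic Nakai--Moishezon theorem \cite[Theorems~4.2 and~5.2]{Zh}. Let $\cY$ be a projective arithmetic variety with smooth generic fiber, and let $\cN$ be a relatively ample line bundle with a smooth metric of positive curvature. If the heights of all algebraic points are bounded below by a positive number, then $H^0(\cY, m\cN)$ has a basis of sections of sup-norm less than $1$ for all large $m$.

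\begin{Theorem}\label{thm:fano}
Let $\cY$ be a normal scheme, flat and projective over $O_K$, whose generic fiber $X$ is a Fano manifold. Assume that $-K_{\cY/O_K}$ is $\QQ$-Cartier and relatively ample, and that the smooth locus of $\cY$ meets every fiber. Let $\phi$ be a continuous plurisubharmonic weight on $-K_X$, with height function $h_\phi$. Put $\epsilon_0 = \epsilon(-K_X)$. Then
\begin{multline*}
\inf_{x \in X(\overline K)} h_\phi(x) + \frac{1}{2[K:\QQ]} \sum_\sigma \log \int_{X_\sigma} e^{-\phi} \\
\leq \frac12 \log \left( \gamma_n \frac{((-K_X)^n)}{\epsilon_0^n} \right) + \frac n2 \int_0^1 \log \Bigl( 1 - \frac{\epsilon_0 y}{n+1} \Bigr)\, d\rho(y).
\end{multline*}
\end{Theorem}

Here $\epsilon_0 \leq n + 1$ by \cite[Theorem~1.7]{BS}, so the last term is defined and negative.

\begin{proof}
Let $a = \inf h_\phi$, which is finite because $-K_X$ is ample. Put $\phi' = \phi - 2a$, so that $\inf h_{\phi'} = 0$. Let $\cX$ be the smooth locus of $\cY$, and put $\cN = -K_{\cX}$.

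We claim that $(\cN, \phi')$ is semi-ample. Let $\eta > 0$. By Richberg's regularization theorem, there is a smooth weight $\phi''$ of positive curvature with $\phi' + \eta \leq \phi'' \leq \phi' + 2\eta$. Then $\inf h_{\phi''} > 0$. By Zhang's theorem and the end of \S\ref{subsec:systems}, there is a free system on $\cN$ of weight at most $\phi'' + \eta \leq \phi' + 3\eta$. This proves the claim.

Now $\cM = 0$ and $\Lambda = O_K$, so
\[
h(\cX, \cN, \phi') = -a - \frac{1}{2[K:\QQ]} \sum_\sigma \log \int_{X_\sigma} e^{-\phi} .
\]
By Theorem~\ref{thm:cy} with $f = \mathrm{id}$ and $L = -K_X$, this is at least $-\frac12 \log C(-K_X, \epsilon)$ for every positive rational number $\epsilon < \epsilon_0$. Finally,
\[
\log C(-K_X, \epsilon) = \log \left( \gamma_n \frac{((-K_X)^n)}{\epsilon^n} \right) + n \int_0^1 \log \Bigl( 1 - \frac{\epsilon y}{n+1} \Bigr)\, d\rho(y),
\]
and we let $\epsilon$ tend to $\epsilon_0$.
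\end{proof}

Theorem~\ref{thm:C} follows, since $\epsilon_0 \geq 1/b_n$ by Remark~\ref{rem:AS}, and $((-K_X)^n)$ is bounded in terms of $n$ by \cite{KMM}.

\subsection{Relationship with the known cases}\label{subsec:compare}
We close by testing the constant $\gamma_n$ in two cases where the truth is known.

First let $X = \PP^n$, so that $\epsilon_0 = n+1$. Since $n \int_0^1 \log(1-y)\, d\rho(y) = H_{n+1} - (n+1)$, the right hand side of Theorem~\ref{thm:fano} is
\[
\frac12 \log \frac{\pi^n}{n!} + \frac{n+1}{2} (H_{n+1} - 1).
\]
This is the normalized height of $\PP^n_{\ZZ}$ for the volume-normalized Fubini--Study metric, which is the extremal case in the conjecture of \cite{AB1}.

Let $\overline{V}$ be a Hermitian vector bundle of rank $n+1$ on $\Spec(O_K)$, and let $\cY$ be the space of lines in $V$ with its Fubini--Study metric. Then $\int_{X_\sigma} e^{-\phi} = \pi^n/n!$. Writing $\widehat\mu$ for the normalized slope, the height of a line $\ell \subset V \otimes \overline K$ is $(n+1)(\widehat\mu(\overline V) - \widehat\mu(\overline\ell))$. So Theorem~\ref{thm:fano} becomes
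\[
\sup_\ell \widehat\mu(\overline \ell) \geq \widehat\mu(\overline V) - \frac12 (H_{n+1} - 1).
\]
This is Zhang's absolute Minkowski theorem with Zhang's constant, which is optimal by Gaudron and R\'emond \cite{GR}. Consequently, in no dimension can $\gamma_n$ be replaced by a smaller number in Proposition~\ref{prop:step}, in Theorem~\ref{thm:psef} or in Theorem~\ref{thm:fano}.

Next let $X$ be an elliptic curve. Then $\epsilon(L) = \deg L$, and Corollary~\ref{cor:cy} gives
\[
h_F(X) \geq -\frac12 \log \pi - \frac34 = -1.32236\ldots
\]
Bost's bound in this case is $-\frac12 \log (2\pi^2) = -1.4913\ldots$, and the minimum of $h_F$, attained at $j = 0$, is $-1.32111\ldots$ \cite{De}. For abelian varieties of higher dimension, Bost's bound has the advantage that it involves no polarization. We do not know whether the same can be achieved for all Calabi--Yau varieties.

\end{document}
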